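# Faster Edge Coloring by Parity Certificates

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Edge Coloring problem asks for the chromatic index of a simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta$. Akmal and Koana solved it in $2^{m-3n/5}\operatorname{poly}(n)$ time and polynomial space. Recent subexponential algorithms for Set Cover improve the exponent, but on dense graphs it remains $n^{2-o(1)}$.

We give a deterministic algorithm that runs in $2^{\tilde O(n^{3/2})}$ time and polynomial space. When $\Delta\ge\sqrt n\,\operatorname{polylog} n$, it runs in $2^{\tilde O(n)}$ time.

The algorithm rests on a structural result. In a regular graph of such large degree, we can mark $\tilde O(n)$ edges so that the graph is $\Delta$-edge-colorable exactly when the marked edges have a coloring that meets certain parity conditions.

## 1 Introduction

The *chromatic index* $\chi'(G)$ of a simple graph $G$ is the least number of matchings that cover its edges. Edge Coloring is the problem of computing it. Vizing [21] showed that $\chi'(G)\in\{\Delta,\Delta+1\}$, and Holyer [8] showed that deciding between the two values is NP-hard. We write $O^*$ to hide factors polynomial in $n$, and $\tilde O$ to hide factors polynomial in $\log n$.

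Björklund, Husfeldt, Kaski and Koivisto [5] solved the problem in $O^*(2^m)$ time and polynomial space. Akmal and Koana [1] lowered the time to $O^*(2^{m-3n/5})$. Preprints by Anthropic [2] and OpenAI [15] have since refuted the Exponential Time Hypothesis. Building on them, Koana, Kumabe and Nederlof [10] gave a subexponential algorithm for Set Cover with small sets. Edge Coloring is an exact cover problem with triples on $O(n\Delta)$ elements, so their result applies to it.

To our knowledge, the best bounds from earlier work are

- $2^{O(n\Delta\log\log n/\sqrt{\log n})}$ time in polynomial space, by [10], and
- polynomial time when $\Delta\ge 2\lfloor (n-1)/8\rfloor$, by the proof of the Overfull Conjecture for large graphs due to Chen, Folz and Shan [6].

In the worst case the exponent is still $n^{2-o(1)}$. Whether it must be nearly quadratic is a well-known question [1, 12, 13]:

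> *Can Edge Coloring be solved in $2^{O(n^{2-c})}$ time for some constant $c>0$?*

We show that it can, for every $c<1/2$.

**Theorem 1.1.** *There is a deterministic algorithm that solves Edge Coloring in $2^{\tilde O(n^{3/2})}$ time and polynomial space.*

This follows from a stronger bound for graphs of large degree.

**Theorem 1.2.** *There is a deterministic algorithm that solves Edge Coloring on graphs with $\Delta\ge\sqrt n\log^{400}n$ in $2^{\tilde O(n)}$ time and polynomial space.*

Neither theorem relies on [2, 10, 15]. The algorithms compute $\chi'(G)$ but do not output a coloring, and we have not optimized the powers of $\log n$.

The Satisfiability Hypothesis [14, 18] asserts that formulas of length $s$ need $2^{s^{1-o(1)}}$ time. Under it, the reduction of Kowalik and Socała [12] shows that List Edge Coloring needs $2^{n^{2-o(1)}}$ time, so Theorem 1.1 separates the two problems. Under the same hypothesis, Holyer's reduction shows that Edge Coloring needs $2^{n^{1-o(1)}}$ time. The natural goal is therefore $2^{\tilde O(n)}$ time for all graphs. We do not reach it when $\Delta$ is polynomially large but below $\sqrt n$; Section 7 explains why.

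### 1.1 Our Techniques

We first make the graph regular. We then remove $\tilde O(n)$ edges so that every remaining part is *robust*, meaning roughly that it has no nontrivial cut with only $\tilde O(\Delta)$ edges. A coloring of the removed edges can extend only if each color is missing at an even number of vertices of each part. We prove that this condition suffices, provided the removed edges may be recolored. The algorithm simply tries all colorings of the removed edges.

The proof has three ingredients.

1. *Kempe smoothing.* The parity condition lets us join two-colored paths into chains that can be swapped independently. Swapping them spreads every color evenly over a part.
2. *Completing expanders.* If a part is a nearly regular bipartite expander, we free a small palette on almost all of its vertices. We finish the other colors with random perfect matchings, and then apply König's theorem.
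3. *Splitting the palette.* A robust part may be a very poor expander. We split the colors into palettes of polylogarithmic size and distribute the edges so that each palette sees a disjoint union of good expanders, plus a few edges that repair parities.

The closest earlier work is [6]. For $\Delta$ at least about $n/4$, it also colors the edges outside some dense parts with the right parities, balances the missing colors, and extends the coloring inside. It has a bounded number of parts, each with constant expansion. Here the number of parts, and the inverse of their expansion, may be polynomial in $n$.

Finishing with König's theorem goes back to Perković and Reed [16]; see also Ferber and Jain [7]. Our elimination of a small vertex set resembles the cover-down step of iterative absorption [3]. We find expanders by a density argument in the style of Komlós and Szemerédi [11].

**Organization.** Section 2 collects tools. Section 3 develops Kempe smoothing. Sections 4 and 5 complete expanders and robust parts. Section 6 proves Theorems 1.1 and 1.2, and Section 7 discusses what remains open.

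## 2 Preliminaries

**General Notation.** Let $N$ be a sufficiently large upper bound on the number of vertices and colors. Put
$$\ell=\lceil\log_2N\rceil,\qquad \phi=\ell^{-3},\qquad \varepsilon=\ell^{-46},\qquad\delta=\ell^{-60},\qquad L=\ell^{500}.$$
"With high probability" (whp) means with probability at least $1-N^{-C}$ for any constant $C$ we need. For a vector $b$ indexed by vertices, $b(X)=\sum_{v\in X}b(v)$. We write $\deg W$ for the degree vector of an edge set or edge weighting $W$, and $\partial X$ for the set of edges leaving $X$.

**Matrices and Matchings.** We write $\lambda_2$ for the second largest adjacency eigenvalue and $s_2$ for the second largest singular value. We use the following standard facts.

- Deleting vertices does not increase $\lambda_2$.
- A bipartite graph with maximum degrees $a$ and $b$ on its two sides has adjacency norm at most $\sqrt{ab}$.
- (Cheeger) A weighted graph of conductance $h$ has normalized $\lambda_2$ at most $1-h^2/2$.
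- (Hall) A bipartite graph with sides of size $s$ and minimum degree at least $s/2$ has a perfect matching.
- (Birkhoff) A fractional perfect matching of a bipartite graph is a convex combination of perfect matchings.
- (König) A $d$-regular bipartite graph is $d$-edge-colorable.

**Concentration and Rounding.** Besides the inequalities of Chernoff, Hoeffding and McDiarmid, we use two results. In dimension one, the first includes Bernstein's inequality.

**Proposition 2.1 (Matrix Freedman [19]).** *Let $X_1,X_2,\dots$ be martingale differences that are symmetric matrices of dimension $O(N)$. Suppose $\|X_j\|\le R$ and $\|\sum_j\mathbb E[X_j^2\mid\text{past}]\|\le V$. Then whp all partial sums have norm $O(\sqrt{V\ell}+R\ell)$.*

**Proposition 2.2 (Beck–Fiala [4]).** *If every column of $A$ has $\ell_1$-norm at most $t$, then for every vector $x$ with entries in $[0,1]$ there is a $0/1$ vector $x'$ with $\|A(x-x')\|_\infty\le2t$.*

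**Cuts and Factors.**

**Proposition 2.3 (Cut Counting [9]).** *A multigraph on $O(N)$ vertices with minimum cut at least $\lambda>0$ has $N^{O(\alpha)}$ cuts of size at most $\alpha\lambda$, for each $\alpha\ge1$.*

**Proposition 2.4 (Räcke Decomposition [17]).** *Every connected graph on $O(N)$ vertices has a laminar family $\mathcal L$ of vertex sets, containing the whole vertex set, with two properties. Each vertex lies in $O(\ell)$ members. If $|b(X)|\le|\partial X|$ for all $X\in\mathcal L$, then $|b(X)|\le O(\ell^4)|\partial X|$ for all vertex sets $X$.*

A *sign vector* is a map $\sigma$ from the vertices to $\{0,\pm1\}$. Put $\sigma(uv)=\sigma(u)+\sigma(v)$ and $\|\sigma\|_W=\sum_{e\in W}|\sigma(e)|$. Note that $\sigma\cdot\deg W=\sum_{e\in W}\sigma(e)$.

**Lemma 2.5 (Factor Criterion).** *Let $W$ be a 4-edge-connected graph and $f$ an integer vector with even sum. If $|\sigma\cdot(f-\frac12\deg W)|\le\frac14\|\sigma\|_W$ for every sign vector $\sigma$, then $W$ has a subgraph with degree vector $f$.*

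*Proof.* Unit vectors $\sigma$ show that $f\ge0$. By Tutte's theorem [20], we must check that
$$f(S)-f(T)+\sum_{v\in T}\deg_{W-S}(v)\ge q$$
for all disjoint $S,T$. Here $q$ counts the components $C$ of $W-S-T$ for which $f(C)+e(C,T)$ is odd. If $S=T=\emptyset$, then $q=0$. Otherwise let $\sigma=1_S-1_T$. The left side equals $\sigma\cdot(f-\frac12\deg W)+\frac12\|\sigma\|_W\ge\frac14\|\sigma\|_W$. Each component sends at least four edges to $S\cup T$, so $q\le\frac14\|\sigma\|_W$. ∎

## 3 Kempe Smoothing

Consider a graph, a partition of its vertices into *parts*, and a proper coloring of some edges from a palette $P$. A color is *missing* at a vertex if no edge there has that color, and *present* otherwise. The coloring is *even* if every color is missing at an even number of vertices of every part.

A part $Q$ is *tight* if its vertices have degree $|P|$ and every uncolored edge meeting $Q$ lies inside $Q$. Fix an even coloring and a tight part $Q$, and let $H$ be the graph of uncolored edges on $Q$. Then each $v\in Q$ misses exactly $\deg_H(v)$ colors. We say that $Q$ *can be completed* if the colored edges together with $E(H)$ have an even proper coloring. This coloring may differ from the old one on the old edges.

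Let $V_i\subseteq Q$ be the set where color $i$ is missing, and let $Z_i=Q\setminus V_i$. A *recoloring within* $J\subseteq P$ reassigns colors from $J$ to the edges currently colored from $J$, so that the result is proper and even. It preserves the number of colors of $J$ missing at each vertex.

**Chains.** Fix colors $i\ne j$. The edges with these colors form paths and cycles. The ends of the paths are the vertices missing exactly one of $i$ and $j$, and every part contains an even number of them. In each part other than $Q$, pair up these ends by a fixed rule that depends only on the set of ends.

This joins paths into *chains* with both ends in $Q$, and into closed walks, which we ignore. The ends of the chains partition $V_i\triangle V_j$ into pairs. Swapping $i$ and $j$ on a chain keeps the coloring proper and even, and leaves the set of $(i,j)$-chains unchanged. Inside $Q$, it moves the two ends between $V_i$ and $V_j$ and changes no other missing color.

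Let $\tau$ be either the zero vector or a $\pm1$ vector describing a bipartition of $H$. A color $i$ is *balanced* if $\tau(V_i)=0$. In both cases $\sum_{i\in P}\tau(V_i)=\tau\cdot\deg H=0$.

The *charge* of a chain is the sum of $\tau(v)(1_{V_i}(v)-1_{V_j}(v))$ over its two ends, so it is $0$ or $\pm2$. The charges add up to $\tau(V_i)-\tau(V_j)$. A swap subtracts the charge from $\tau(V_i)$, adds it to $\tau(V_j)$, and negates it.

**Lemma 3.1 (Balancing).** *If $\sum_{i\in J}\tau(V_i)=0$, then some recoloring within $J$ makes all colors of $J$ balanced.*

*Proof.* Every $\tau(V_i)$ is even. If they are not all zero, choose $i,j\in J$ with $\tau(V_i)>0>\tau(V_j)$. Some chain has charge $2$, and swapping it lowers $\sum_{h\in J}|\tau(V_h)|$. ∎

If $i$ and $j$ are balanced, there are equally many positive and negative chains. Pair each positive chain with a negative one. These pairs and the chains of charge zero are called *blocks*. A block has at most four ends, and swapping any set of blocks preserves balance.

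**Lemma 3.2 (Smoothing).** *Under the hypothesis of Lemma 3.1, choose uniformly a recoloring within $J$ that makes all colors of $J$ balanced. Let $Y\subseteq Q$ and $t>0$. With probability at least $1-|J|^2e^{-t^2/(8|Y|)}$, every $i\in J$ satisfies*
$$|Z_i\cap Y|\le t+\frac1{|J|}\sum_{j\in J}|Z_j\cap Y|.$$

*Proof.* Fix $i\ne j$ in $J$, and condition on the coloring up to swaps of $(i,j)$-chains. Pair the positive and negative chains uniformly at random, and condition on the resulting blocks. All balanced colorings in the class have the same number of pairings. Hence the coloring is now uniform among those obtained by swapping sets of blocks.

Thus $|Z_i\cap Y|-|Z_j\cap Y|$ is a sum of independent symmetric terms, one per block. Each term is bounded by the number of ends of its block in $Y$, so the squares of the bounds sum to at most $4|Y|$. Apply Hoeffding's inequality, take a union bound over $i,j$, and average over $j$. ∎

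For a family of statistics with little overlap, we can get a much smaller error.

**Lemma 3.3 (Equalizing).** *Let $\Sigma$ be a family of sign vectors on $Q$, with each vertex in the support of at most $\ell^2$ of them. There is a recoloring in which all colors are balanced and*
$$\Big|\sigma(V_i)-\frac{\sigma\cdot\deg H}{|P|}\Big|\le\ell^4\qquad\text{for all }\sigma\in\Sigma,\ i\in P.$$

*Proof.* First apply Lemma 3.1. For a pair $i,j$, each block contributes a vector of $\ell_1$-norm at most $4\ell^2$ to $(\sigma(V_i)-\sigma(V_j))_{\sigma\in\Sigma}$, and swapping the block negates this vector. By Proposition 2.2 we can therefore replace $\sigma(V_i)$ and $\sigma(V_j)$ by their average, up to error $O(\ell^2)$, for all $\sigma$ at once. A *round* does this for every pair in a maximum matching of the colors.

Exact averaging along a random maximum matching at least halves the expected squared distance of a vector from its mean. So some sequence of $10\ell$ matchings gives an averaging matrix with all entries within $N^{-2}$ of $1/|P|$. Averaging does not increase the maximum norm, so the errors of these rounds add up to $O(\ell^3)$. Finally, the mean of $\sigma(V_i)$ over $i$ is $\sigma\cdot\deg H/|P|$. ∎

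## 4 Completing Expanders

A *$(d,\alpha,\gamma)$-expander* is a bipartite graph with all degrees in $[(1-\alpha)d,d]$ and $\lambda_2\le(1-\gamma)d$.

**Lemma 4.1 (Flat Matchings).** *A $(d,\alpha,\phi/2)$-expander with equal sides and $\alpha\le\phi/20$ has a distribution on perfect matchings in which each edge has probability $(1\pm8\alpha/\phi)/d$.*

*Proof.* The second smallest Laplacian eigenvalue is at least $\phi d/4$. So $|\partial X|\ge\phi d|X|/8$ whenever $X$ has at most half of the vertices.

The vector $b(v)=1-\deg(v)/d$ has entries in $[0,\alpha]$ and equal sums on the two sides. Treat it as a supply on one side and a demand on the other. By the max-flow min-cut theorem, there are edge weights $y$ with $|y_e|\le8\alpha/(\phi d)$ and $\deg y=b$. Then $1/d+y$ is a fractional perfect matching, and Birkhoff's theorem applies. ∎

**Lemma 4.2 (Vertex Sampling).** *Let $M$ have at most $N$ rows and columns, with $\|M\|\le1$. Keep row $y$ with probability $p_y\ge p$, independently of other rows. Keep column $x$ with probability $q_x$, independently of other columns. Divide the kept rows by $\sqrt{p_y}$ and the kept columns by $\sqrt{q_x}$ to get $M'$. Suppose the squared norms of row $y$ and column $x$ of $M$ are at most $\kappa p_y$ and $\kappa q_x$, where $\kappa\ell\le1$. Then whp*
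$$s_2(M')^2\le s_2(M)^2+O(\sqrt{\kappa\ell}/p).$$

*Proof.* Write $M'=\Pi^{1/2}M\Xi^{1/2}$ with random diagonal matrices $\Pi,\Xi$ whose means are identity matrices. By Proposition 2.1, both $M\Xi M^\top-MM^\top$ and $M^\top\Pi M-M^\top M$ have norm $O(\sqrt{\kappa\ell})$. So $M'M'^\top$ is within $O(\sqrt{\kappa\ell}/p)$ of $\Pi^{1/2}MM^\top\Pi^{1/2}$, which has the same nonzero eigenvalues as $M^\top\Pi M$. ∎

The proof does not need the rows to be independent of the columns. We use this in Section 5.

**Theorem 4.3 (Expander Completion).** *Let $Q$ be a tight part of an even coloring with $|P|=r\ge\ell^{130}$. If its uncolored graph $H$ is an $(r,4\varepsilon,\phi)$-expander, then $Q$ can be completed.*

*Proof.* Let $\tau$ describe the bipartition of $H$. Put $\eta=\ell^{-10}$, $\zeta=\ell^{-20}$ and $\rho=\ell^{-45}\ge4\varepsilon$. Coloring an edge of $H$ preserves evenness and every $\tau(V_i)$.

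**Step 1: reserving a palette.** By Lemma 3.2, we may assume that all colors are balanced and that each vertex has at most $2\rho r$ neighbors in each $Z_i$.

Starting from $r$, repeatedly halve and round up. Let $I$ be a set of colors whose size is the first term below $2\ell^{22}$, and put $Z=\bigcup_{i\in I}Z_i$. Each vertex has at most $4\ell^{-23}r$ neighbors in $Z$, so $|Z|\le5\ell^{-23}|Q|$. The degree bounds also give $|\tau(Q)|\le\rho|Q|$.

Choose independent random sets $Y,Y'\subseteq Q$ with densities $\eta$ and $\zeta$. The following hold whp.

- Each vertex has $(1\pm2\rho)\eta r$ neighbors in $Y$ and at most $2\zeta r$ in $Y'$.
- $\lambda_2(H[Y])\le(1-\phi+o(\phi))\eta r$. This is Lemma 4.2 for the biadjacency matrix divided by $r$, with $\kappa=1/(\eta r)$.
- $|\tau(Y)|\le2\rho|Q|$, and $Y'\setminus(Y\cup Z)$ has at least $\zeta|Q|/3$ vertices on each side.

We can therefore add vertices of $Y'$ to $Y\cup Z$ to get a set $U$ with $\tau(Q\setminus U)=0$. Each vertex has at most $3\zeta r$ neighbors in $U\setminus Y$. So the edges of $H[U]$ that meet $U\setminus Y$ have adjacency norm $O(\sqrt{\eta\zeta}\,r)=o(\phi\eta r)$.

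Process the colors $i\in I$ in turn. The set $U\setminus Z_i=V_i\setminus(Q\setminus U)$ has equal sides. Earlier colors have used at most $|I|$ edges at each vertex. So the uncolored graph on $U\setminus Z_i$ is a $(d,O(\ell^{-10}),\phi/2)$-expander for some $d=(1+o(1))\eta r$. By Lemma 4.1 it has a perfect matching, which we color $i$. Afterwards, every color of $I$ is missing exactly on $Q\setminus U$.

**Step 2: eliminating $U$.** We color all remaining edges at the vertices of $U$, one vertex at a time. Throughout, each unprocessed vertex of $Q$ has at least $(1-2\eta)r$ uncolored edges.

Suppose the current vertex $u$ has $s$ uncolored edges. It misses $s$ colors, none in $I$. Apply Lemma 3.2 within $P\setminus I$, so that each of these colors is missing at the far ends of at least $s/2$ of the $s$ edges. Conversely, each far end has at most $2\eta r\le s/2$ colors present. By Hall's theorem we can assign the colors missing at $u$ to its uncolored edges.

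The vertices of $U$ now miss no colors, so we make them singleton parts and replace $Q$ by $Q\setminus U$. The uncolored graph is an $(r,2\eta,\phi)$-expander, and all colors of $I$ are missing at all its vertices.

**Step 3: shrinking the palette.** Call a color *finished* if it is missing nowhere in $Q$. We finish the colors outside $I$ in phases, each reducing the number of unfinished colors from $d$ to $d'=\lceil d/2\rceil$. Let $A_t$ be the adjacency matrix of the uncolored graph when $t$ colors remain. We maintain two invariants:

- At the start of a phase, the minimum degree is at least $(1-\alpha)d$ with $\alpha\le3\eta$.
- At all times, $\lambda_2(A_t)\le(1-\phi/2)t$.

Let $J$ be the set of unfinished colors outside $I$, so $|J|\ge\lfloor d/2\rfloor$. By Lemma 3.2 within $J$, we may assume that these colors are balanced and that each vertex has at most $8\eta d$ neighbors in each $Z_i$, $i\in J$.

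Choose $d-d'$ colors of $J$ at random, to be finished in this phase. Each color of $J$ survives with probability at most $d'/d$. By Hoeffding's inequality, the next phase starts with $\alpha$ larger by $O(\sqrt{\ell/d})$. These increases sum to $O(\ell^{-21/2})<\eta$, which gives the first invariant.

Suppose $t$ colors remain and $i$ is the next chosen color. The uncolored graph on $V_i$ is a $(t,22\eta,\phi/2)$-expander with equal sides. Sample a perfect matching from Lemma 4.1 and color it $i$. If $M$ is its adjacency matrix, then
$$\frac{A_{t-1}}{t-1}-\frac{A_t}{t}=\frac{A_t/t-M}{t-1}.$$
This has norm $O(1/d)$. In $A_t/t-\mathbb EM$, the edges inside $V_i$ contribute norm $O(\eta/\phi)$, and the edges meeting $Z_i$ contribute norm $O(\sqrt\eta)$.

Apply Proposition 2.1 to the centered increments, stopping the process if the second invariant fails. Whp, throughout the phase,
$$\|A_t/t-A_d/d\|=O\big(\eta/\phi+\sqrt\eta+\sqrt{\ell/d}\big)=O(\ell^{-5}).$$
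There are at most $\ell$ phases, so $\lambda_2(A_t)/t\le1-\phi+O(\ell^{-4})$. Hence the second invariant holds.

At the end only $I$ remains. The uncolored graph is $|I|$-regular and bipartite, and König's theorem colors it. ∎

## 5 Completing Robust Parts

A simple graph $H$ of maximum degree at most $k$ is *robust* if

1. its minimum degree is at least $(1-\delta)k$,
2. every cut with more than $k/4$ vertices on each side has at least $Lk$ edges, and
3. it is bipartite, or at least $3Lk$ edges must be deleted to make it bipartite.

**Theorem 5.1 (Robust Completion).** *Let $Q$ be a tight part of an even coloring with $k\ge\sqrt N\ell^{320}$ colors. If its uncolored graph $H$ is robust, then $Q$ can be completed.*

The proof takes up this section. Let $\tau$ describe the bipartition of $H$ if there is one, and let $\tau=0$ otherwise. Write $\|\sigma\|$ for $\|\sigma\|_H$.

### 5.1 Testing Degree Vectors

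**Lemma 5.2 (Cheap Cuts).** *Every $X\subseteq Q$ with $|X|\le|Q|/2$ has $|\partial X|\ge\min\{Lk,k|X|/2\}$. If a sign vector has $\|\sigma\|<Lk$, then $\|\sigma-c\tau\|_1\le2\|\sigma\|/k$ for some $c\in\{0,\pm1\}$.*

*Proof.* If $|X|\le k/4$, each vertex of $X$ has at least $k/2$ neighbors outside $X$. Together with condition 2, this proves the first claim.

For the second claim, it suffices to find $c$ such that $\sigma-c\tau$ has support of size at most $k/4$. Indeed, subtracting $c\tau$ changes no value $\sigma(e)$, and each vertex of such a support has at least $k/2$ neighbors outside it.

Let $X$ be the support of $\sigma$, so $|\partial X|<Lk$. If $|X|\le k/4$, take $c=0$. Otherwise $|Q\setminus X|\le k/4$, and in fact $|Q\setminus X|<2L$. Deleting the edges that meet $Q\setminus X$ or have $|\sigma(e)|=2$ leaves a bipartite graph. There are fewer than $3Lk$ such edges, so $H$ is bipartite.

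Each of the sets $\{\sigma=\tau\}$ and $\{\sigma=-\tau\}$ has fewer than $Lk$ leaving edges. They cannot both have size at most $k/4$, since $|Q|>3k/4$. So one of them contains all but at most $k/4$ vertices. ∎

In particular, $\|\sigma\|\ge k/2$ unless $\sigma\in\{0,\pm\tau\}$.

The *double cover* $\hat H$ has vertices $v^+,v^-$ for each $v\in Q$, and edges $u^+v^-,u^-v^+$ for each edge $uv$. A vertex set $Y$ of $\hat H$ defines the sign vector $\sigma_Y(v)=1_Y(v^+)-1_Y(v^-)$. We have $\|\sigma_Y\|\le|\partial Y|$, with equality if $Y$ never contains both copies of a vertex. Every sign vector arises from a set of this last kind.

Each component of $\hat H$ has minimum cut at least $k/2$. If $H$ is bipartite, the components are copies of $H$. Otherwise, a nontrivial set $Y$ either has $\sigma_Y\ne0$ or consists of both copies of a nontrivial subset of $Q$.

Apply Proposition 2.4 to each component of $\hat H$. Let $\Sigma$ consist of the vectors $\sigma_Y$ for the resulting sets $Y$. Each vertex is in the support of at most $\ell^2$ of them. Call a vector $b\in\mathbb R^Q$ *$\gamma$-small* if $|\sigma\cdot b|\le\gamma\|\sigma\|$ for all $\sigma\in\Sigma$.

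**Lemma 5.3 (Test Vectors).**

(a) *If $b$ is $\gamma$-small, then $|\sigma\cdot b|\le\gamma\ell^5\|\sigma\|$ for every sign vector $\sigma$.*

(b) *Suppose $\tau\cdot b=0$, $\|b\|_\infty\le\gamma k$, and $|\sigma\cdot b|\le\gamma\|\sigma\|$ for all $\sigma\in\Sigma$ with $\|\sigma\|\ge Lk$. Then $b$ is $2\gamma$-small.*

*Proof.* For (a), apply Proposition 2.4 to $\hat b(v^\pm)=\pm b(v)$, noting that $\hat b(Y)=\sigma_Y\cdot b$. Part (b) follows from Lemma 5.2. ∎

Recolor as in Lemma 3.3 for this family $\Sigma$. Take a complete binary tree of height $h$, where $\ell^{130}\le k/2^h<2\ell^{130}$. Give the root the whole palette. Split the palette $P_\nu$ of each node $\nu$ at random between its children, with sizes differing by at most one.

Put $p_\nu=|P_\nu|/k$, and let $f_\nu(v)$ count the colors of $P_\nu$ missing at $v$. Whp, at most $2\delta|P_\nu|$ colors of $P_\nu$ are present at any vertex of $Q$. Fix such a splitting. Lemmas 3.3 and 5.3(b) then show that
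$$f_\nu-p_\nu\deg H\quad\text{is }O(\delta p_\nu)\text{-small for every node }\nu.\tag{1}$$

### 5.2 Sampling Expanders

Call $x\in Q$ a *guest* of a set $B\subseteq Q$ if $x$ has at least $L$ neighbors in $B$. Let $\Gamma(B)$ be the bipartite graph that $H$ defines between $B$ and a disjoint copy of its set of guests.

**Lemma 5.4 (Classes).** *There are disjoint sets $B_1,B_2,\dots\subseteq Q$, called classes, with the following properties.*

(a) *Each class $B$ has $|B|\ge L$. Every vertex set $Y$ of $\Gamma(B)$ with $|Y\cap B|\le|B|/2$ has $|\partial Y|\ge k|Y\cap B|/(10\ell)$.*

(b) *Each $x\in Q$ has at most $\delta k$ neighbors outside the classes of which it is a guest.*

*Proof.* Let $S$ be the set of vertices not yet in a class, and put $d=k|S|/N$. While $d\ge10\ell L$, we find a new class as follows.

Consider the bipartite graph between $S$ and a copy of $Q$. Give weight $k$ to vertices of $S$ and weight $d$ to vertices of the copy, and write $\mu$ for total weight. Choose a nonempty induced subgraph $\Gamma$ maximizing $\alpha=e(\Gamma)/(\mu(\Gamma)\log_2\mu(\Gamma))$. The whole graph has at least $k|S|/2$ edges and weight at most $2k|S|$, so $\alpha\ge1/(10\ell)$.

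For any partition $(Y,Y')$ of $\Gamma$ into nonempty sets, maximality gives
$$e(Y,Y')\ge\alpha\big(\mu(\Gamma)\log_2\mu(\Gamma)-\mu(Y)\log_2\mu(Y)-\mu(Y')\log_2\mu(Y')\big)\ge\alpha\min\{\mu(Y),\mu(Y')\}.$$
Let $B$ be the side of $\Gamma$ inside $S$. Taking $Y$ to be one vertex of the other side shows that its degree is at least $\alpha d\ge L$. Hence $\Gamma\subseteq\Gamma(B)$ and $|B|\ge\alpha d$, and (a) follows.

Each new class takes at least a $k/(10\ell N)$ fraction of $S$. So there are at most $10\ell^2N/k$ classes, and finally $|S|<10\ell LN/k$. The number of neighbors counted in (b) is thus at most $20\ell^2LN/k\le\delta k$. ∎

**Lemma 5.5 (Random Labels).** *There are edge-disjoint spanning subgraphs of $H$, namely $K_t$ for each leaf $t$ and $W_\nu$ for each node $\nu$, and there is a vector $g\in\mathbb R^Q$, such that the following hold.*

(a) *Each $K_t$ is a vertex-disjoint union of $(|P_t|,4\varepsilon,\phi)$-expanders, each with at least $L/(40\ell)$ vertices. We call their vertex sets the* pieces *of $t$.*

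(b) *Each $W_\nu$ contains at least an $\varepsilon p_\nu/(2\ell)$ fraction of every cut of $H$. Also, $\|\sigma\|_{W_\nu}\ge\frac{\varepsilon p_\nu}{2\ell}\|\sigma\|$ for every sign vector $\sigma$.*

(c) *The vector $\deg K_t-p_tg$ is $O(\delta p_t)$-small, and $\deg W_\nu-\frac{\varepsilon p_\nu}\ell\deg H$ is $O(\delta p_\nu)$-small.*

*Proof.* For an edge $xy$, draw an arc $x\to y$ if $y$ lies in a class of which $x$ is a guest. Call an edge *usable* if it carries an arc. Give an arc weight $w(x\to y)=1/2$ if the reverse arc exists, and weight $1$ otherwise.

Let $w_0(v)$ be the weight entering $v$, and let $w_a(v)$ be the weight from $v$ into $B_a$. Their total $w(v)$ is the number of usable edges at $v$, which lies in $[(1-2\delta)k,k]$. Put $\pi_a(v)=w_a(v)/w(v)$ for $a\ge0$. Lemma 5.4 gives

- $\pi_0(y)\ge1/(20\ell)$ if $y$ lies in a class,
- $\pi_a(x)\ge L/(2k)$ if $x$ is a guest of $B_a$, and
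- $1-\pi_0(v)\ge1/3$ for all $v$.

For each leaf $t$, every vertex $v$ independently takes *role* $a$ with probability $\pi_a(v)$. The $a$-th piece consists of the vertices of $B_a$ with role $0$ and all vertices with role $a$. The pieces partition $Q$, and whp each has at least $L/(40\ell)$ vertices.

If an edge $xy$ joins a vertex $x$ of role $a\ge1$ to a vertex $y\in B_a$ of role $0$, set
$$z_t(xy)=p_t\frac{w(x\to y)}{\pi_a(x)\pi_0(y)}.$$
Set $z_t=0$ on other edges. Then $\mathbb Ez_t(e)=p_t$ for each usable edge $e$, and $z_t(e)\le40\ell|P_t|/L$. We establish three properties that hold whp.

*Edge and vertex sums.* Bernstein's inequality gives $\sum_tz_t(e)\le1+\varepsilon$ for every edge $e$. Given the role of $v$, the weighted degree $\deg z_t(v)$ is a sum of independent terms with mean $p_tw(v)$. So it equals $p_tw(v)\pm\delta|P_t|$.

*Large test vectors.* Let $\sigma\in\Sigma$ have $\|\sigma\|\ge Lk$. Let $\psi$ be either $e\mapsto\sigma(e)$ or $e\mapsto|\sigma(e)|$. We claim that $\Psi=\sum_e\psi(e)z_t(e)/p_t$ is within $\delta\|\sigma\|$ of its mean.

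First reveal which vertices have role $0$. Changing this for one vertex $v$ changes the conditional mean by $O(\ell\sum_{e\ni v}|\psi(e)|)$. The squares of these bounds sum to $O(\ell^2k\|\sigma\|)$, so McDiarmid's inequality bounds the deviation by $O(\ell^{3/2}\sqrt{k\|\sigma\|})$.

Now reveal the other roles. Then $\Psi$ is a sum of independent terms, one for each vertex of nonzero role. Each term is $O(\ell k)$, and their expected absolute values sum to $O(\ell\|\sigma\|)$. Bernstein's inequality gives a further deviation of $O(\ell^{3/2}\sqrt{k\|\sigma\|}+\ell^2k)$. The total is $O(\ell^2\|\sigma\|/\sqrt L)$, as required.

*Expansion.* Weight $\Gamma(B_a)$ by $w$. A set $Y$ as in Lemma 5.4(a) has cut weight $c\ge k|Y\cap B_a|/(20\ell)$ and volume at most $2k|Y\cap B_a|+c$. So the conductance is at least $1/(41\ell)$. By Cheeger's inequality, the matrix
$$M[y,x]=\frac{w(x\to y)}{\sqrt{w_0(y)w_a(x)}}$$
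has $\|M\|=1$ and $s_2(M)\le1-4\phi$. Its rows have squared norm at most $2/L$, and its columns at most $20\ell/k$.

Apply Lemma 4.2 with row probabilities $\pi_0$, column probabilities $\pi_a$ and $\kappa=40\ell/L$. This gives $s_2(M')\le1-3\phi$. On the piece, $z_t(xy)=p_t\sqrt{w(x)w(y)}\,M'[y,x]$. So the weighting $z_t$ has $\lambda_2\le(1-3\phi)|P_t|$ there.

Fix roles with all these properties. Independently place each edge $e$ in $K_t$ with probability $(1-3\varepsilon)z_t(e)$, in $W_\nu$ with probability $\varepsilon p_\nu/\ell$, and otherwise in none of these graphs. The tree has at most $\ell$ levels, so the probabilities sum to at most $1$.

By Proposition 2.1, whp the degrees and the adjacency matrix of $K_t$ are within $O(\sqrt{\ell|P_t|})\le\delta|P_t|$ of their means. This proves (a).

For (b), apply Proposition 2.3 to $H$ and to the components of $\hat H$. For $j\ge1$, there are $N^{O(j)}$ cuts and sign vectors of value at most $jk$. Every nonzero value is at least $k/2$, and $k\varepsilon p_\nu/\ell\ge\ell^{83}$. Chernoff's inequality and a union bound give (b).

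For (c), take $g(v)=(1-3\varepsilon)w(v)$ and use Lemma 5.3(b). Both vectors in (c) are degree vectors of edge weightings, so they are orthogonal to $\tau$. Their entries are bounded as required, by the vertex sums above and Bernstein's inequality. For $\sigma\in\Sigma$ with $\|\sigma\|\ge Lk$, the claim about $\Psi$ controls both the conditional mean and the variance of $\sigma\cdot\deg K_t$. The last sampling step adds an error of $O(\sqrt{\ell p_t\|\sigma\|})\le\delta p_t\|\sigma\|$. The same error bound, with $p_\nu$ in place of $p_t$, applies to $W_\nu$. ∎

### 5.3 Splitting the Palette

The graphs $K_t$ have approximately the right degrees. We now use the graphs $W_\nu$ to make the degrees exact.

**Lemma 5.6 (Exact Splitting).** *The edges of $H$ can be partitioned into graphs $G_t$, one for each leaf, with $K_t\cup W_t\subseteq G_t$ and $\deg G_t=f_t$.*

*Proof.* Let $E_\nu$ be the union of all graphs from Lemma 5.5 indexed by $\nu$ or its descendants. By Lemma 5.5(c),
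$$\deg E_\nu-p_\nu g'\quad\text{is }O(\ell\delta p_\nu)\text{-small},\tag{2}$$
where the vector $g'$ depends only on the height of $\nu$.

Working down from the root, which receives $H$, we give each node a graph $G_\nu\supseteq E_\nu$ with $\deg G_\nu=f_\nu$. Let $\nu$ have children $1$ and $2$. Put $\theta=p_1/p_\nu$, $W=W_\nu$ and $F=G_\nu\setminus E_\nu$.

By Proposition 2.2, there is $F_1\subseteq F$ with $|\sigma\cdot(\deg F_1-\theta\deg F)|=O(\ell^2)$ for all $\sigma\in\Sigma$. This quantity vanishes if $\|\sigma\|=0$, and otherwise $\|\sigma\|\ge k/2$. So $\deg F_1-\theta\deg F$ is $\delta p_\nu$-small.

We seek a subgraph of $W$ with degree vector $f=f_1-\deg E_1-\deg F_1$. This vector has even sum because the coloring is even. Since $f_\nu=\deg E_1+\deg E_2+\deg W+\deg F$, we have
$$f-\tfrac12\deg W=(f_1-\theta f_\nu)-\big((1-\theta)\deg E_1-\theta\deg E_2\big)-(\deg F_1-\theta\deg F)+(\theta-\tfrac12)\deg W.$$
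The first three terms are $O(\ell\delta p_\nu)$-small, by (1), (2) and the choice of $F_1$. By Lemmas 5.3(a) and 5.5(b), their inner product with any sign vector $\sigma$ is $O(\ell^{-54}p_\nu\|\sigma\|)=O(\ell^{-7}\|\sigma\|_W)$. The last term contributes at most $\|\sigma\|_W/|P_\nu|$.

The graph $W$ is 4-edge-connected by Lemmas 5.2 and 5.5(b). So Lemma 2.5 provides the subgraph. Child $1$ receives it together with $E_1\cup F_1$, and child $2$ receives the rest of $G_\nu$. ∎

### 5.4 Repairing Parities

Fix a leaf $t$, and number its colors $1,\dots,r$. Keep only the edges colored from $P_t$ and the edges of $G_t$. In this graph, with palette $P_t$, the coloring is even and $Q$ is tight. Put $R=G_t\setminus K_t$. Each vertex of $Q$ has at most $4\varepsilon r$ edges outside $K_t$.

**Lemma 5.7 (Parity Repair).** *After a recoloring within $P_t$, we can color $R$ so that the coloring is even for the partition in which $Q$ is replaced by the pieces of $t$.*

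*Proof.* Contract every piece to a vertex. Since $R\supseteq W_t$, Lemmas 5.2 and 5.5 show that every cut of the contracted graph $R$ has at least
$$\frac{\varepsilon p_t}{2\ell}\cdot\frac{kL}{80\ell}\ge r^4\ell^2$$
edges. Here we used $r\le2\ell^{130}$.

Choose a random recoloring as in Lemma 3.2, using the zero vector for $\tau$. Independently mark each edge of $R$ with probability $1/r$, and give it a uniform index from $\{1,\dots,r-1\}$. A marked edge with index $i$ is an *$i$-link* if no adjacent edge of $R$ is marked, and both $i$ and $i+1$ are missing at both its ends. All links together form a matching.

We claim that, with positive probability, the $i$-links connect the pieces for every $i$. Consider a cut of the contracted graph with $s$ edges. Greedily choose $s'\ge s/(2r^2)$ of them, no two adjacent or joined by an edge of $R$.

Apply Lemma 3.2 to their $2s'$ ends, with deviation $s'/10$. Except with probability $r^2e^{-s'/1600}$, every color is present at no more than $s'/5$ of these ends. Then, for each $i$, at least $s'/2$ chosen edges have $i$ and $i+1$ missing at both ends. These edges are $i$-links independently, each with probability at least $1/(2r^2)$.

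So the probability that the cut lacks an $i$-link for some $i$ is at most $2r^2e^{-s/(8r^4)}$. By Proposition 2.3 there are $e^{O(s/(r^4\ell))}$ cuts of size $s$. Summing over $s\ge r^4\ell^2$ proves the claim.

Give each $i$-link color $i$. Color the rest of $R$ greedily, also avoiding color $i+1$ next to any $i$-link. This is possible because at most $8\varepsilon r+2<r$ colors are forbidden for an edge.

Now process $i=1,\dots,r-1$ in order. The number of pieces in which $i$ is missing an odd number of times is even. As the $i$-links connect the pieces, some set of $i$-links has odd degree exactly at those pieces. Recolor that set with $i+1$. This repairs color $i$ and affects no earlier color.

Finally, in each piece the number of missing colors, summed over its vertices, is twice the number of uncolored edges. So color $r$ also has the right parity. ∎

*Proof of Theorem 5.1.* For each leaf $t$, apply Lemma 5.7. Every piece is then a tight part whose uncolored graph is a $(|P_t|,4\varepsilon,\phi)$-expander. Complete the pieces one after another by Theorem 4.3. Different leaves involve disjoint edges and disjoint colors, so their colorings combine. The result colors all of $H$ and is even for the original partition. ∎

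## 6 Edge Coloring Algorithm

Put $k=\Delta$. By Vizing's theorem, it suffices to decide whether $G$ is $k$-edge-colorable. We may assume that $n$ is large. Set $N=n\lceil\log_2n\rceil^{61}$. The hypothesis of Theorem 1.2 then implies $k\ge\sqrt N\ell^{320}$, which we assume in the next two lemmas.

### 6.1 Making the Graph Regular

**Lemma 6.1 (Regularization).** *In polynomial time we can construct a simple $k$-regular graph $G^+$ with at most $N$ vertices that is $k$-edge-colorable if and only if $G$ is.*

*Proof.* Let $q(v)=k-\deg_G(v)$. For each power of two $q\le k$, divide the vertices with $q\le q(v)<2q$ into groups of size $\lceil\delta q/2\rceil$, allowing one smaller group. Give each group $2q$ new vertices, and join each member $v$ to $q(v)$ of them. Add isolated new vertices, if needed, until the set $A$ of new vertices has size at least $3k$. Then $|A|=O(n/\delta)$, and the vertices of $A$ have degree at most $\delta k$.

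Any $k$-edge-coloring of $G$ extends to the new edges. To see this, process each group one vertex at a time. When $v$ is reached, fewer than $q(v)/2$ members of its group have been processed. So each new neighbor has fewer than $q(v)/2$ colors present, and each color is present at fewer than $q(v)/2$ new neighbors. Hall's theorem applies.

Take two copies of this graph, with copies $A_1,A_2$ of $A$. On each $A_i$, add the $j$-th power of a cycle, where $j=\lfloor k/4\rfloor$. The vertices of $A_1$ and $A_2$ now need between $k/3$ and $k$ further edges each, with the same demands on both sides. The total demand of a side is at least $k^2$, the square of an upper bound on each demand. So the Gale–Ryser theorem gives a simple bipartite graph between $A_1$ and $A_2$ meeting these demands. Adding it produces $G^+$.

We check that $H=G^+[A_1\cup A_2]$ is robust. Condition 1 is immediate. Condition 3 holds because $H$ contains a clique of size $j+1$. For condition 2, consider a cut with more than $k/4$ vertices on each side.

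- Suppose both sides have at least $k/20$ vertices in the same $A_i$. Any $j+1$ consecutive vertices of its cycle form a clique. If one such clique has at least $j/10$ vertices on each side, the cut has $\Omega(k^2)$ edges. Otherwise the same side has fewer than $j/10$ vertices in all these cliques. Each of its vertices in $A_i$ then has $\Omega(k)$ cut edges, again giving $\Omega(k^2)$.
- Otherwise the cut differs from $(A_1,A_2)$ in fewer than $k/10$ vertices, so it has $\Omega(k^2)$ edges.

Now suppose $G$ is $k$-edge-colorable. Color $G^+-E(H)$ identically on the two copies. Take $A_1\cup A_2$ as one part and all other vertices as singletons. This coloring is even, so Theorem 5.1 colors $G^+$. The converse holds because $G\subseteq G^+$. ∎

### 6.2 Finding the Parts

**Lemma 6.2 (Decomposition).** *Given a simple $k$-regular graph on at most $N$ vertices, we can find in $2^N\operatorname{poly}(N)$ time and polynomial space a set $F$ of $O(N\ell^{560})$ edges and a vertex partition with the following property. Every edge outside $F$ lies inside a part, and each part is either a singleton or induces a robust graph once $F$ is deleted.*

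*Proof.* We maintain a set $X$ of discarded vertices, a partition of the other vertices, and the set $F$. Initially $X$ and $F$ are empty and there is one part. Repeatedly apply the first available rule, checking robustness after deleting $F$.

1. If a vertex outside $X$ has more than $\delta k$ edges in $F$, move it to $X$ and add all its edges to $F$.
2. If a part violates condition 2, split it along a violating cut and add that cut to $F$.
3. If a part violates condition 3, add fewer than $3Lk$ edges to $F$ to make it bipartite.

We test the rules by enumerating vertex subsets.

As long as $|X|\le\delta k/2$, each part has more than $k/8$ vertices, so there are at most $8N/k$ parts. Bipartite parts stay bipartite under all rules. Hence rules 2 and 3 are each used at most $8N/k$ times, and together they add at most $32LN$ edges.

A vertex discarded during this period has at least $\delta k/2$ of those edges, since at most $|X|$ of its edges lead to $X$. Therefore
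$$|X|\le\frac{128LN}{\delta k}<\frac{\delta k}2,\tag{3}$$
and the period lasts until the process ends. We get $|F|\le32LN+k|X|=O(LN/\delta)$. Finally, make the vertices of $X$ singleton parts. ∎

*Proof of Theorem 1.2.* Construct $G^+$ by Lemma 6.1 and apply Lemma 6.2 to it. Enumerate all $k^{|F|}$ assignments of colors to $F$, and accept if one is proper and even. This takes $2^{\tilde O(n)}$ time and polynomial space.

Suppose $G^+$ has a $k$-edge-coloring, and restrict it to $F$. The vertices of a part that miss color $i$ are exactly those covered by edges of color $i$ outside $F$. These edges lie inside the part, so the restriction is even and the algorithm accepts.

Conversely, suppose $F$ has an even proper coloring. Every part is tight. Applying Theorem 5.1 to the nonsingleton parts in turn gives a $k$-edge-coloring of $G^+$. Lemma 6.1 transfers the answer to $G$. ∎

*Proof of Theorem 1.1.* If $\Delta\ge\sqrt n\log^{400}n$, apply Theorem 1.2. Otherwise $m=\tilde O(n^{3/2})$, and we try all $\Delta^m=2^{\tilde O(n^{3/2})}$ assignments of colors. ∎

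## 7 Conclusion

We lowered the worst-case exponent of Edge Coloring from $n^{2-o(1)}$ to $\tilde O(n^{3/2})$, and to $\tilde O(n)$ when $\Delta\ge\sqrt n\operatorname{polylog}n$. The algorithm has three steps.

- **Step 1.** Embed the input in a regular graph.
- **Step 2.** Remove $\tilde O(n)$ edges so that all remaining parts are robust.
- **Step 3.** Search for an even coloring of the removed edges.

The remaining question is whether $2^{\tilde O(n)}$ time is possible for every $\Delta$. Our proof uses $\Delta\ge\sqrt n\operatorname{polylog}n$ in an essential way in Lemma 5.4(b) and in inequality (3). In both places, $\tilde O(n/\Delta)$ exceptional vertices must make up only a small fraction of any neighborhood.

The second use seems harder to avoid. At smaller degrees, discarding exceptional vertices can force us to discard their neighbors, and this can spread through the whole graph. Overcoming it appears to require a completion theorem that allows a constant fraction of the edges at some vertices to be colored already.

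It would also be interesting to know whether Edge Coloring can be solved in polynomial time when $\Delta\ge cn$, for every fixed $c>0$.

## References

1. S. Akmal and T. Koana. Faster edge coloring by partition sieving. STACS 2025. arXiv:2501.05570.
2. Anthropic. Preprint giving a subexponential algorithm for 3-SAT, October 2026, as cited in [10].
3. B. Barber, D. Kühn, A. Lo and D. Osthus. Edge-decompositions of graphs with high minimum degree. *Adv. Math.* 288, 2016.
4. J. Beck and T. Fiala. "Integer-making" theorems. *Discrete Appl. Math.* 3, 1981.
5. A. Björklund, T. Husfeldt, P. Kaski and M. Koivisto. Narrow sieves for parameterized paths and packings. *J. Comput. Syst. Sci.* 87, 2017.
6. G. Chen, F. Folz and S. Shan. A sharp form of the Overfull Conjecture. arXiv:2611.32763, 2026.
7. A. Ferber and V. Jain. 1-factorizations of pseudorandom graphs. *Random Struct. Algorithms* 57, 2020.
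8. I. Holyer. The NP-completeness of edge-coloring. *SIAM J. Comput.* 10, 1981.
9. D. R. Karger and C. Stein. A new approach to the minimum cut problem. *J. ACM* 43, 1996.
10. T. Koana, S. Kumabe and J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.
11. J. Komlós and E. Szemerédi. Topological cliques in graphs II. *Combin. Probab. Comput.* 5, 1996.
12. Ł. Kowalik and A. Socała. Tight lower bounds for list edge coloring. SWAT 2018.
13. M. Lewenstein, S. Pettie and V. Vassilevska Williams. Structure and hardness in P. *Dagstuhl Reports* 6(11), 2016.
14. MIT Hardness Group et al. ETH is dead, long live SH. arXiv:2611.02650, 2026.
15. OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.
16. L. Perković and B. Reed. Edge coloring regular graphs of high degree. *Discrete Math.* 165/166, 1997.
17. H. Räcke. Minimizing congestion in general networks. FOCS 2002. See also H. Räcke, C. Shah and H. Täubig, Computing cut-based hierarchical decompositions in almost linear time, SODA 2014.
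18. R. E. Stearns and H. B. Hunt III. Power indices and easier hard problems. *Math. Systems Theory* 23, 1990.
19. J. A. Tropp. Freedman's inequality for matrix martingales. *Electron. Commun. Probab.* 16, 2011.
20. W. T. Tutte. The factors of graphs. *Canad. J. Math.* 4, 1952.
21. V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. *Diskret. Analiz* 3, 1964.
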